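\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bI}{\mathbb I}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
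\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\bft}{\mathbf t}
\newcommand{\ii}{\mathbf i}
\newcommand{\Db}{\mathcal D^b_{\rm coh}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Gamma conjecture II for toric complete intersections]{Gamma conjecture II without semisimplicity for toric complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gamma conjecture II describes the Stokes structure of a semisimple Dubrovin connection by a full exceptional collection. Its extension by Sanda and Shamoto drops semisimplicity and uses a semiorthogonal decomposition instead. We prove this extension for every smooth complete intersection of nef divisors in a smooth projective toric variety. The result covers the whole cohomology, at every ambient parameter in the domain of convergence, and does not need the Fano condition. It contains the theorem of Hu, Ke, Li and Su that Gamma conjecture II holds for del Pezzo surfaces. We first show that the conjectured property propagates from one general parameter to all parameters. We then verify it at such a parameter by following a toric minimal model program with Mellin--Barnes integrals. The non-ambient classes are reached through correspondences on the universal complete intersection.
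\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quantum cohomology of a variety and its derived category are expected to decompose in the same way. Dubrovin \cite{Dub98} gave the first precise form of this expectation: for a Fano manifold with semisimple quantum cohomology, the monodromy data of the quantum differential equation should come from a full exceptional collection. Gamma conjecture II of Galkin, Golyshev and Iritani \cite{GGI16} specifies the correspondence by means of the $\widehat\Gamma$-integral structure \cite{Iri09,KKP08}. Sanda and Shamoto \cite{SS20} extended the conjecture to the non-semisimple case.

We recall their statement, following \cite[Section 2.4]{Iri23}. Let $Y$ be a smooth projective variety and $\cS$ the space of flat sections of its Dubrovin connection. Let $K(Y)$ be the topological $K$-group, including the odd part, and let $\cZ^K:K(Y)\to\cS$ be the $\widehat\Gamma$-framing. Let $u_1,\dots,u_N$ be the distinct eigenvalues of quantum multiplication by the Euler vector field at a parameter $\bft$. A phase $\phi\in\bR$ is \emph{admissible} if the numbers $\Im(e^{-\ii\phi}u_i)$ are distinct, and we then number the eigenvalues so that these decrease. There is a Stokes decomposition
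\[
\cS=\cS_{u_1}(\bft,\phi)\oplus\dots\oplus\cS_{u_N}(\bft,\phi).
\]
Here $\cS_u(\bft,\phi)$ consists of the flat sections $y$ with $\|e^{u/z}y(\bft,z)\|\le e^{o(1/|z|)}$ as $z\to0$ along each ray of the sector $|\arg z-\phi|\le\pi/2$.

\begin{definition}
We say that $Y$ satisfies \textbf{Gamma-II at $\bft$} if, for every admissible phase $\phi$, there is a semiorthogonal decomposition $\Db(Y)=\langle\cA_1,\dots,\cA_N\rangle$ such that $\cZ^K(K(\cA_i))$ spans $\cS_{u_i}(\bft,\phi)$ for all $i$.
\end{definition}

Sanda and Shamoto conjectured this property for Fano manifolds. They assume that the connection is of exponential type, in which case their decomposition of $\cS$ is the one above. When the eigenvalues are simple, Gamma conjecture II asks in addition that each $\cA_i$ be generated by an exceptional object.

Gamma conjecture II is known for Grassmannians \cite{GGI16}, toric Fano manifolds \cite{FZ19} and quadrics \cite{HK23}. Hu, Ke, Li and Su \cite[Theorem 1.4]{HKLSu} proved it for del Pezzo surfaces. Milnor hypersurfaces \cite{HKLSo} and a $\bP^1$-bundle over the quadric threefold \cite{Li26} have been treated since. Without semisimplicity, Sanda and Shamoto settled Fano complete intersections of index at least two in projective space. Shen and Shoemaker \cite{SS25} studied standard flips, keeping only the Novikov variable of the extremal curve.

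Let $X$ be a smooth projective toric variety and $L_1,\dots,L_k$ nef line bundles on it. By a \emph{toric complete intersection} we mean the nonempty zero locus $\iota:Y\hookrightarrow X$ of a transverse section of $\bigoplus_jL_j$. Classes in $H_{\rm amb}=\iota^*H^*(X)$ are called \emph{ambient}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $Y$ be a toric complete intersection. The Dubrovin connection on $H^*(Y)$, with parameter in $H_{\rm amb}$, converges near the large radius limit. At every point of its domain of convergence $B\subset H_{\rm amb}$, the variety $Y$ satisfies Gamma-II. If $Y$ is Fano, then $B$ contains $\iota^*H^2(X)$.
\end{thm}

No positivity is required of $-K_Y$ or of $-K_X-\sum_jL_j$. The flat sections take values in all of $H^*(Y)$, including the odd and the non-ambient classes. Taking $\bft=\mathbf 0$ gives the first corollary.

\begin{coro}
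The conjecture of Sanda and Shamoto holds for every Fano toric complete intersection.
\end{coro}

The blow-up of $\bP^2$ at $r$ points is a complete intersection in $\bP^2\times(\bP^1)^r$, and all its cohomology is ambient. In this way we recover \cite[Theorem 1.4]{HKLSu}, together with a statement at the non-semisimple points.

\begin{coro}\label{cor:dP}
A del Pezzo surface $Y$ satisfies Gamma-II on the whole domain of convergence of its big quantum cohomology, in particular on $H^2(Y)$. The components can be chosen to be generated by exceptional collections, and Gamma conjecture II holds for $Y$.
\end{coro}

The outline of the proof is taken from \cite{HKLSu}: show that a property is global, then test it near a boundary of the parameter space. The global property there is Gamma-I, which concerns one simple rightmost eigenvalue. We treat the whole spectrum at once and do not use Gamma conjecture I. Let $B^\circ\subset B$ be the locus where the number of distinct eigenvalues is maximal. The next statement holds for any smooth projective $Y$, with $B$ as in Section \ref{sec:conn}.

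\begin{thm}[Global Gamma-II]\label{thm:global}
If $Y$ satisfies Gamma-II at one point of $B^\circ$, then it satisfies Gamma-II at every point of $B$.
\end{thm}

The main work is to find one such point. The category $\Db(Y)$ is a category of factorizations on the total space of $\bigoplus_jL_j^{-1}$, and a toric minimal model program cuts it into pieces. We bound the flat section of an object of each piece by a truncated hypergeometric series. At each wall of the program we sum this series in one direction by a Mellin--Barnes integral. The result is a series of the same kind, attached either to the next chamber or to the wall. Two choices make this induction close. We truncate because the series diverge in general, and we allow nonlinear phase functions because they arise from saddle points. This bounds the ambient part of each flat section. The remaining part is controlled by an algebra of correspondences which acts on $H^*(Y)$, and acts faithfully on the equivariant cohomology of $X$.

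\begin{remark}
Several ideas come from earlier work. The categorical decompositions are those of Kawamata \cite{Kaw06}, Ballard--Favero--Katzarkov \cite{BFK19} and Halpern-Leistner \cite{HL15}. The link between windows and Mellin--Barnes contours appears in \cite{BH06,HHP08,HR13,AL23}. The picture in which the remaining branes flow to saddle points is found in the physics literature \cite{HR13,CLR18}. Our convergence argument follows Iritani \cite{Iri07}. Theorem \ref{thm:global} extends the isomonodromy argument of \cite[Section 4]{GGI16}. Section \ref{sec:corr} adapts Voisin's use of the fibre square of a universal family \cite{Voi13}, and its faithfulness statement is modelled on \cite{BL06}.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} says nothing about parameters outside $H_{\rm amb}$, where the eigenvalues may split further. We also do not prove that a component with $K$-group of rank one is always generated by an exceptional object. For del Pezzo surfaces we check this directly.
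\end{remark}

Section 2 collects the background. Section 3 proves Theorem \ref{thm:global} and derives a criterion for Gamma-II. In Section 4 we verify the criterion for toric complete intersections, assuming two technical propositions. These are proved in Sections 5 and 6.

\section{Brief review of the $\widehat\Gamma$-integral structure and of windows}

\subsection{The Dubrovin connection}\label{sec:conn}
We follow \cite[Section 1]{Iri23}. In flat coordinates dual to classes $T_a$, the connection is
\[
\nabla_a=\partial_a+z^{-1}T_a\star_\bft,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}\mathsf{Eu}\star_\bft+\mu,
\]
where $\mathsf{Eu}$ is the Euler vector field and $\mu=(\deg-\dim Y)/2$. Write $\bft=\bft^{(2)}+\tau$ with $\bft^{(2)}\in H^2(Y)$, and put $q^d=e^{\bft^{(2)}\cdot d}$. Define
\begin{equation}\label{eq:L}
\cL\gamma=\gamma+\sum_{(d,l)\ne(0,0)}\frac{q^d}{l!}\,\ev_{1*}\Big(\frac{\ev_2^*\gamma}{-z-\psi_2}\prod_{i=3}^{l+2}\ev_i^*\tau\cap[\overline M_{0,l+2}(Y,d)]^{\rm vir}\Big)
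\end{equation}
and
\[
\cZ^K(V)=(2\pi)^{-\dim Y/2}\,\cL\,e^{-\bft^{(2)}/z}z^{-\mu}z^{c_1(Y)}\,\widehat\Gamma_Y\,(2\pi\ii)^{\deg/2}\ch V .
\]
The parameter varies in a simply connected domain $B$ of a graded subspace of $H^{\rm even}(Y)$ containing $c_1(Y)$. We assume that $B$ contains a neighbourhood of a large radius limit and that $\nabla$ converges on $B$. Flat sections are continued to $B\times\widetilde{\bC^\times}$.

The map $\cZ^K$ identifies $K(Y)\otimes\bC$ with $\cS$. The nondegenerate pairing
\[
[y,y')=\big(y(\bft,e^{-\pi\ii}z),y'(\bft,z)\big)
\]
corresponds to the Euler pairing on $K^0(Y)$, and to $-\ii$ times the Euler pairing on $K^1(Y)$.

\subsection{Semiorthogonal decompositions}
The components of a semiorthogonal decomposition of $\Db(Y)$ are admissible and can be mutated. In particular, any subset of them generates an admissible subcategory. The projection functors are Fourier--Mukai functors \cite{Kuz11}. They induce a splitting $K(Y)=\bigoplus_iK(\cA_i)$, semiorthogonal for the Euler pairing. The group $K(\cA_i)$ is the topological $K$-theory of the dg category $\cA_i$, so its rank is invariant under dg equivalences \cite{Bla16,Per22}. We write $\cS(\cA)$ for the span of $\cZ^K(K(\cA))$.

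\subsection{Factorizations and windows}\label{sec:windows}
A \emph{model} $\sM$ consists of a lattice $\bL$ and nonzero weights $Q_i\in\bL^\vee$, $i\in I$, spanning $\bL^\vee_\bR$. The torus $G=\bL\otimes\bC^\times$ acts on $\bC^I$ with these weights. Put $\kappa=\sum_iQ_i$. For $\xi\in\bL_\bR^\vee$ the semistable locus is
\[
U_\xi=\{x\in\bC^I:\xi\in\operatorname{cone}(Q_i:x_i\ne0)\}.
\]
Let $A$ be a smooth quasi-projective variety, called the \emph{parameter space}. Let a torus $H$ act on $A$ and diagonally on $\bC^I$. Let $w$ be a $G$-invariant and $H$-semi-invariant function on $\bC^I\times A$. We write $\cD(\sM,\xi)$ for the derived category of coherent $G\times H$-equivariant factorizations of $w$ on $U_\xi\times A$.

A \emph{wall} is a hyperplane spanned by weights. Let $\xi'$ lie on exactly one wall, with primitive normal $\lambda\in\bL$, and suppose that $\nu=\kappa(\lambda)>0$. Put $a_i=Q_i(\lambda)$ and split $I=I_+\sqcup I_0\sqcup I_-$ according to the sign of $a_i$. Set
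\[
b=-\sum_{i\in I_-}a_i,\qquad \xi_\pm=\xi'\pm\delta\kappa\quad(\delta>0\text{ small}).
\]
Choose $\varpi\in\bL^\vee$ with $\varpi(\lambda)=1$. The lattice $\bL'=\ker\varpi$ and the weights indexed by $I_0$ form a model $\sM'$, to which we restrict $w$.

Let $Z\subset S\subset U_{\xi'}$ be defined by the vanishing of $x_i$ for $i\notin I_0$ and for $i\in I_-$, respectively. Then $S$ is a vector bundle over $Z$. The functor $\Upsilon_n:\cD(\sM',\xi')\to\cD(\sM,\xi')$ pulls back to $S$, twists by $n\varpi$ and pushes forward. We denote its image by the same symbol. The \emph{window} $\cW_{[n,n']}\subset\cD(\sM,\xi')$ consists of the objects whose derived restriction to $Z$ has $\lambda$-weights in $[n,n']$. We use the following facts from \cite[Section 3]{BFK19}.
\begin{enumerate}
\item[(W1)] Restriction gives equivalences
\[
\cW_{[n,n+b-1]}\simeq\cD(\sM,\xi_-),\qquad \cW_{[n,n+b+\nu-1]}\simeq\cD(\sM,\xi_+).
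\]
\item[(W2)] Each $\Upsilon_n$ is fully faithful, and for $n'-n\ge b$,
\[
\cW_{[n,n']}=\langle\Upsilon_n,\cW_{[n+1,n']}\rangle=\langle\cW_{[n,n'-1]},\Upsilon_{n'-b}\rangle .
\]
\end{enumerate}
The two decompositions in (W2) are exchanged by duality, which reverses weights and replaces $w$ by $-w$. Thus, for $n_0\le n_1\le n_0+\nu$,
\begin{equation}\label{eq:sod}
\cD(\sM,\xi_+)=\langle\Upsilon_{n_0},\dots,\Upsilon_{n_1-1},\ \cW_{[n_1,n_1+b-1]},\ \Upsilon_{n_1},\dots,\Upsilon_{n_0+\nu-1}\rangle .
\end{equation}
Empty loci and zero components are allowed.

We iterate \eqref{eq:sod} along the ray $\xi-\bR_{\ge0}\kappa$. If this ray meets no wall, we call $(\sM,\xi)$ \emph{terminal}. Otherwise let $\xi'$ be its first point on a wall. The \emph{children} of $(\sM,\xi)$ are $(\sM,\xi_-)$ and $\nu$ copies of $(\sM',\xi')$. We call $\xi$ \emph{generic} if, at every stage of this recursion, the starting point is on no wall and the walls are met one at a time. This excludes finitely many hyperplanes. The recursion produces a finite tree.

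A choice of $n_0,n_1$ at each vertex, with a matching of the $\nu$ copies to the functors $\Upsilon_n$, gives a \emph{terminal decomposition} of $\cD(\sM,\xi)$. Its components $\cA_\ell$ are indexed by the terminal vertices $\ell$. Up to dg equivalence, $\cA_\ell$ is independent of the choices. We will use the following functoriality.
\begin{enumerate}
\item[(F)] The components are preserved by pullback and proper pushforward along equivariant maps of parameter spaces compatible with the potentials, by tensoring with perfect complexes on $A$, and by shrinking $H$.
\end{enumerate}
Indeed, these operations preserve the windows and commute with $\Upsilon_n$.

Finally we recall Kn\"orrer periodicity, in the equivariant form of \cite{Hir17}. Let $f$ be a regular section of a vector bundle $V$ on a smooth quasi-projective variety, viewed as a function on the total space of $V^\vee$. Pullback to $V^\vee|_{f^{-1}(0)}$ followed by pushforward is an equivalence from $\Db(f^{-1}(0))$ to the category of factorizations of $f$ that are equivariant for fibre scaling. Its composite with restriction to the zero section is the pushforward from $f^{-1}(0)$.

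\section{Gamma-II over the whole parameter space}

\subsection{The growth filtration}
For $y\in\cS$ and $c\in\bR$ put
\begin{align*}
h_y(\bft,\theta)&=\limsup_{r\to0^+}\,r\log\|y(\bft,re^{\ii\theta})\|,\\
F^c(\bft,\theta)&=\{y\in\cS:h_y(\bft,\theta)\le-c\}.
\end{align*}
For $u\in\bC$ write $u^\theta=\Re(e^{-\ii\theta}u)$. Eigenvalues always refer to $\mathsf{Eu}\star_\bft$.

\begin{lemma}\label{lem:growth}
\begin{enumerate}
\item If $y\ne0$, then $h_y(\bft,\theta)=-u^\theta$ for some eigenvalue $u$. The dimension of $F^c(\bft,\theta)$ is the number of eigenvalues with $u^\theta\ge c$, counted with multiplicity.
\item The subspace $F^c(\bft,\theta)$ is locally constant in $(\bft,\theta)$ wherever $c$ differs from all $u^\theta$.
\item If $h_y(\bft,\theta-\pi)+h_{y'}(\bft,\theta)<0$, then $[y,y')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $1/r$, the coefficient matrix of the flatness equation tends to $-e^{-\ii\theta}\mathsf{Eu}\star_\bft$. Part (1) is Perron's theorem for such systems \cite[Chapter X]{Har02}.

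The equations in the directions $\bft$ and $\theta$ have coefficients $O(1/r)$. By Gronwall's inequality $h_y$ is locally Lipschitz, uniformly in $y\ne0$. At a point as in (2) we have $F^c=F^{c+\eta}$ for some $\eta>0$. This space is therefore contained in $F^c$ at all nearby points, and the dimensions agree by (1).

Part (3) holds because $[y,y')$ does not depend on $z$.
\end{proof}

For a one-dimensional $F^c$ and $\theta=0$, part (2) is the Global Gamma-I theorem \cite[Theorem 1.1]{HKLSu}. The next lemma is standard for connections of exponential type.

\begin{lemma}\label{lem:stokes}
Let $\phi$ be admissible at $\bft$. Then $\cS=\bigoplus_i\cS_{u_i}(\bft,\phi)$, and $[\cS_{u_j},\cS_{u_i})=0$ for $j>i$. For $|\theta-\phi|\le\pi/2$, the space $F^c(\bft,\theta)$ is the sum of the $\cS_u$ with $u^\theta\ge c$.
\end{lemma}

\begin{proof}
Let $u$ be an eigenvalue and $c=\Im(e^{-\ii\phi}u)$. By Lemma \ref{lem:growth}(1), the dimension of $F^c(\bft,\phi+\frac\pi2)\cap F^{-c}(\bft,\phi-\frac\pi2)$ is at least the multiplicity of $u$. Let $y\neq0$ lie in this intersection, and put $h=h_y(\bft,\cdot)$. By the Phragm\'en--Lindel\"of principle, $h''+h$ is a nonnegative measure \cite[Lecture 8]{Lev96}. Moreover
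\[
\int_{\phi-\pi/2}^{\phi+\pi/2}\cos(\theta-\phi)\,(h''+h)=h(\phi+\tfrac\pi2)+h(\phi-\tfrac\pi2)\le0 .
\]
Hence $h(\theta)=-v^\theta$ on this interval, for some $v\in\bC$ with $\Im(e^{-\ii\phi}v)=c$. By Lemma \ref{lem:growth}(1), $v$ is an eigenvalue. So $v=u$ and $y\in\cS_u$.

The spaces $\cS_u$ have distinct growth rates along a general ray, so their sum is direct. The assertions now follow by counting dimensions and from Lemma \ref{lem:growth}(3).
\end{proof}

\subsection{The global theorem and a criterion}
Call $\theta$ \emph{separating} at $\bft$ if the numbers $u_i^\theta$ are distinct. Say that $F^\bullet(\bft,\theta)$ \emph{lifts} if its steps are the spaces $\cS(\mathcal F)$ for a chain of admissible subcategories $\mathcal F$ running from $0$ to $\Db(Y)$.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose that $F^\bullet(\bft,\theta)$ lifts for one separating $\theta$. By Lemma \ref{lem:stokes}, its steps are the initial segments of the Stokes decomposition of phase $\theta-\pi/2$. They are also the final segments of the one of phase $\theta+\pi/2$. Each decomposition is recovered from these segments by taking orthogonals. Taking the same orthogonals in $\Db(Y)$ lifts both to semiorthogonal decompositions. By Lemma \ref{lem:stokes} again, $F^\bullet(\bft,\theta')$ lifts for all $|\theta'-\theta|\le\pi$. Repeating the argument shows that three conditions are equivalent: Gamma-II holds at $\bft$; the filtration lifts for one separating $\theta$; the filtration lifts for all $\theta$.

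The set $B^\circ$ is the complement of a proper analytic subset, so it is connected and dense. If $\theta$ is separating at a point of $B^\circ$, the flag $F^\bullet(\cdot,\theta)$ is constant near that point by Lemma \ref{lem:growth}(2). Thus Gamma-II is an open and closed condition on $B^\circ$. At an arbitrary point of $B$, the same lemma shows that each step of the filtration is also a step at nearby points of $B^\circ$. So the filtration lifts there too.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $\bft\in B^\circ$, and let $\theta$ be separating at $\bft$. Let $(\cA_\ell)$ and $(\cA'_\ell)$ be the components, in any order, of two semiorthogonal decompositions of $\Db(Y)$, with $\cA_\ell$ dg equivalent to $\cA'_\ell$. Suppose that there are complex numbers $u_\ell$ such that
\[
\cS(\cA_\ell)\subset F^{u_\ell^\theta}(\bft,\theta),\qquad
\cS(\cA'_\ell)\subset F^{-u_\ell^\theta}(\bft,\theta+\pi).
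\]
Then $Y$ satisfies Gamma-II at every point of $B$. If every nonzero $\cA_\ell$ is generated by an exceptional collection, the components at every point can be chosen with the same property.
\end{thm}

\begin{proof}
Put $d_\ell=\dim\cS(\cA_\ell)=\dim\cS(\cA'_\ell)$ and fix $c$. By Lemma \ref{lem:growth}(1), the sum of the $d_\ell$ with $u_\ell^\theta\ge c$ is at most the number of eigenvalues with $u^\theta\ge c$. The second inclusion gives the same inequality with $<c$ in place of $\ge c$. In the sum of the two inequalities both sides equal $\dim\cS$, so each is an equality. Hence $F^c(\bft,\theta)$ is lifted by the subcategory generated by the $\cA_\ell$ with $u_\ell^\theta\ge c$. Now apply the preceding proof. It only mutates and merges components, which gives the last assertion.
\end{proof}

\section{Gamma-II holds for toric complete intersections}

Let $D_1,\dots,D_m$ be the toric divisors of $X$. Consider the model $\sM$ with $\bL=H_2(X,\bZ)$ and weights $Q_i=D_i$, $Q_{m+j}=-L_j$. Fix a generic ample class $\xi$. Since $\xi+\sum_jc_jL_j$ is ample for all $c_j\ge0$, the quotient $U_\xi/G$ is the total space $\cX$ of $\bigoplus_jL_j^{-1}$.

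Put $\bA=\bigoplus_jH^0(X,L_j)$, and let $\cY\subset X\times\bA$ be the zero locus of the universal section $(f_1,\dots,f_k)$. Nef line bundles on $X$ are globally generated, so $\cY$ is a vector bundle over $X$. The variety $Y$ is a smooth fibre of $\cY\to\bA$. The torus $T=(\bC^\times)^{m+k}$ acts on $\bC^{m+k}$, and it acts on $\bA$ so that $w=\sum_jx_{m+j}f_j$ is invariant.

Take $A=\bA$ and $H=T\times\bC^\times$, where the last factor scales the fibres of $\cX$. Kn\"orrer periodicity identifies $\cD(\sM,\xi)$ with the equivariant category $\mathcal D^b_T(\cY)$. Taking for $A$ the point of $\bA$ that defines $Y$, and $H=\bC^\times$, gives $\Db(Y)$. A terminal decomposition therefore has components $\cA^T_\ell\subset\mathcal D^b_T(\cY)$ and $\cA_\ell\subset\Db(Y)$.

Let $\alpha_1,\dots,\alpha_{m+k}$ be the equivariant parameters. Each character $Q$ of $G$ defines a class $Q(p)$ in $H_T^2(X)=H^2_T(\cY)$, and we regard $p$ as an $\bL$-valued class. Put
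\[
\hat D_i=Q_i(p)+\alpha_i,\qquad \hat L_j=-Q_{m+j}(p)-\alpha_{m+j},\qquad
(\gamma,\gamma')=\int_X\gamma\gamma'\prod_j\hat L_j .
\]
Let $\cL^T$ be the operator \eqref{eq:L} for the Gromov--Witten theory of $X$ twisted by the equivariant Euler class of $\bigoplus_jL_j$ \cite{CG07}. The adjoint of $\cL^T(z)$ for this pairing is $\cL^T(-z)^{-1}$.

\subsection{Two technical propositions}\label{sec:tech}
Let $\beta$ range over the compact torus $|\beta_i|=\epsilon_0^{\,i}$, $1\le i\le m+k$, where $\epsilon_0>0$ is small and fixed. The following definitions apply to every vertex of the tree, which we again denote by $(\sM,\xi)$. Its lattice is a sublattice of $H_2(X,\bZ)$, on whose complexification we fix a norm.

Let $\fB(\xi)$ be the set of $J\subset I$ such that $Q_J=(Q_j)_{j\in J}$ is a basis of $\bL_\bR^\vee$ whose cone contains $\xi$. For $s\in\bL_\bC$ put $s_i=Q_i(s)+\beta_i$, and let
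\[
\Pi_J=\{s\in\bL_\bC:s_j\in\bZ_{\le0}\text{ for all }j\in J\}.
\]
On $\Pi_J$ the imaginary part of $s$ is bounded. For $i\notin J$, the number $s_i$ is a rational number of bounded denominator plus a nonzero linear form in $\beta$. By the choice of the torus, it stays at a positive distance from $\bZ$.

Let $x_J\in\bC^I$ be the indicator vector of $J$. For $s\in\Pi_J$, the element $(e^{2\pi\ii s},e^{2\pi\ii\beta})$ of $G\times T$ fixes the point $(x_J,0)\in U_\xi\times\bA$, at which $w$ vanishes. For $E\in\cD(\sM,\xi)$, let $E(s)$ be the supertrace of this element on the derived fibre of $E$. It is bounded on $\Pi_J$.

Let $z\to0$ along the ray $\arg z=\theta$. We write $F\preccurlyeq F'$ if $|F|\le e^{o(1/|z|)}|F'|$, uniformly in $\beta$ and in all variables of summation or integration. Let $\Phi$ be holomorphic on the ball $|\sigma|<2\rho$ in $\bL_\bC$. An \emph{amplitude} is a holomorphic function $a(\sigma)$ on this ball, depending also on $z$ and $\beta$, with $a\preccurlyeq1$. Define the finite sum
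\begin{equation}\label{eq:Theta}
\Theta(E)=\sum_{J\in\fB(\xi)}\sum_{\substack{s\in\Pi_J\\|zs|\le\rho}}
\frac{E(s)\,a(zs)}{|\det Q_J|}\,e^{-\Phi(zs)/z}z^{\kappa(s)}
\prod_{j\in J}\Res_{s_j}\Gamma\prod_{i\in I\setminus J}\Gamma(s_i).
\end{equation}

\begin{prop}\label{prop:MB}
Fix a vertex $(\sM,\xi)$ and $C_0,\epsilon>0$. The following holds for all large $R$. Suppose that
\begin{equation}\label{eq:hyp}
|\Re d\Phi-\kappa\log\rho+R\xi|\le C_0\qquad\text{for }|\sigma|<2\rho .
\end{equation}
Then there are numbers $u_\ell$, indexed by the terminal vertices of the tree of $(\sM,\xi)$, and a finite set $\Xi\subset\bR/2\pi\bZ$, with these properties.
\begin{enumerate}
\item They depend on $\Phi$ only modulo $2\pi\ii\bL^\vee$. We have $|u_\ell-\Phi(0)|\le\rho/2$, and $\#\Xi$ is at most the number of vertices of the tree.
\item If $\theta$ has distance at least $\epsilon$ from $\Xi$, there is a terminal decomposition such that $\Theta(E)\preccurlyeq e^{-u_\ell/z}$ for every amplitude and every $E$ in the $\ell$-th component.
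\end{enumerate}
The estimate is unaffected if the cutoff for $s$ in \eqref{eq:Theta} is moved by a bounded amount.
\end{prop}

For a terminal decomposition, let $\pi^T_\ell$ be the projector on the completion of $H_T^*(X)$ that sends $\ch^TE$ to the Chern character of the $\ell$-th component of $E$. Let $\pi_\ell$ be the corresponding projector on $H^*(Y)$. Its image is spanned by $\ch K(\cA_\ell)$.

\begin{prop}\label{prop:corr}
There are a graded subalgebra $\mathcal C\subset\End_{\bC[\alpha]}H_T^*(X)$ and a graded algebra homomorphism $\operatorname{sp}:\mathcal C\to\End H^*(Y)$ with the following properties.
\begin{enumerate}
\item Multiplication by $\gamma\in H_T^*(X)$ lies in $\mathcal C$ and is sent to multiplication by $\gamma|_Y$.
\item Each coefficient of $\cL^T$ lies in $\mathcal C$ and is sent to the corresponding coefficient of $\cL$. Here curve classes on $Y$ are grouped by their images in $X$.
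\item The projector $\pi^T_\ell$ lies in the degree completion of $\mathcal C$ and is sent to $\pi_\ell$.
\end{enumerate}
\end{prop}

The map $\operatorname{sp}$ kills all elements of complex degree greater than $\dim Y$. So it factors through a finite-dimensional space, and estimates in finitely many degrees pass from $H_T^*(X)$ to $H^*(Y)$.

\subsection{The mirror theorem and its truncation}
After perturbing $\xi$, choose a nef basis $(p_a)$ of $H^2(X,\bZ)$ whose cone contains $\xi$ in its interior. Write $q^d=\prod_aq_a^{p_a\cdot d}$ and use the norm $|d|=\sum_a|p_a\cdot d|$. Choose homogeneous polynomials $P_i$ on $\bL_\bC$ such that the $P_i(p)$ form a basis of $H^*(X)$. Put $t(\sigma)=\sum_it_iP_i(\sigma)$ and $\mathbf y=(q_a,t_i)$. The big $I$-function is the sum over effective classes
\[
\mathcal I=\sum_dq^d\,e^{t(p+dz)/z}\prod_{j=1}^k\prod_{l=1}^{L_j\cdot d}(\hat L_j+lz)\prod_{i=1}^m\frac{\prod_{l\le0}(\hat D_i+lz)}{\prod_{l\le D_i\cdot d}(\hat D_i+lz)} .
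\]
Let $\bI$ be the $\bC[\alpha]$-linear operator that sends $P_i(p)$ to $z\partial_{t_i}\mathcal I$.

By the main theorem of \cite{CK16}, $\mathcal I$ lies on the Lagrangian cone of the twisted theory. Its derivatives then lie in a tangent space of the cone. Explicitly, there is $\tau(\mathbf y)=t(p)+O(q)$ in $H_T^*(X)[[\mathbf y]]$ such that, with $\cL^T$ evaluated at $(q,\tau(\mathbf y))$,
\[
\sP:=\cL^T\bI\in\big(\End_{\bC[\alpha]}H_T^*(X)\big)[z][[\mathbf y]].
\]

Fix an integer $M>2\dim X+k$. In the next lemma we work modulo $(\alpha_1,\dots,\alpha_m)^M$ and treat the $\alpha_{m+j}$ as complex numbers of modulus at most $1$. Let $\bI^{\rm tr}$ be the part of $\bI$ with $|d|\le1/|z|$.

\begin{lemma}\label{lem:birkhoff}
The series $\tau(\mathbf y)$ and $\cL^T$ converge for small $\mathbf y$ and all $z\ne0$. For small $\mathbf y$,
\[
(\cL^T)^{-1}=\bI^{\rm tr}\,\mathsf G+O(e^{-2/|z|})\qquad(z\to0),
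\]
where $\mathsf G$ is bounded and holomorphic in $\alpha$. The bounds are uniform in $\alpha$.
\end{lemma}

\begin{proof}
All coefficients are polynomials in $\alpha$. By the maximum principle we may assume $|\alpha_{m+j}|=1$, and then the pairing is perfect. Write $F^\dagger$ for the adjoint of $F(-z)$.

For a multi-index $\mathbf n$ put $r_{\mathbf n}=1/\max(1,|\mathbf n|)$. Call $F=\sum F_{\mathbf n}(z)\mathbf y^{\mathbf n}$ \emph{tame} if, for some $C$,
\begin{equation}\label{eq:tame}
\|F_{\mathbf n}(z)\|\le C^{1+|\mathbf n|}e^{C/|z|}
\end{equation}
whenever $0<|z|\le r_{\mathbf n}$. Tame series form a ring. The coefficients of $\bI$ satisfy \eqref{eq:tame} as soon as $|z|\le1$ and $|z||d|\le1$. Indeed, the numerators then consist of $O(|d|)$ bounded factors. A denominator of length $l$ contributes at most $C^{1+l}|z|^{-C-l}/l!$. The exponential is at most $e^{C/|z|}$ for $|t_i|\le1$, which bounds its Taylor coefficients.

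Suppose that the $F_{\mathbf n}$ are polynomials in $z$, and put $\|F_{\mathbf n}\|'=\max_{|z|=r_{\mathbf n}}\|F_{\mathbf n}(z)\|$. By the maximum principle these norms are submultiplicative, and $F$ is tame exactly when $\sum\|F_{\mathbf n}\|'\mathbf y^{\mathbf n}$ converges near $0$. So if such an $F$ is tame with $F_0=1$, its inverse is tame. This applies to $\bI^\dagger\bI=\sP^\dagger\sP$, and it follows that $\bI^{-1}$ is tame.

Let $\vartheta$ be the Euler operator in the variables $\mathbf y$, and let $\omega=\sum_ap_a$, which acts nilpotently. The quantum differential equation reads $(z\vartheta+\omega)(\cL^T)^{-1}=(\cL^T)^{-1}\Omega$, with $\Omega$ independent of $z$. Therefore
\[
\mathsf A:=\bI^{-1}(z\vartheta+\omega)\bI=\sP^{-1}(z\vartheta+\Omega)\sP
\]
is tame and has polynomial coefficients. For $\mathbf n\ne0$ this identity gives
\[
(z|\mathbf n|+\operatorname{ad}\omega)\sP_{\mathbf n}+\Omega_{\mathbf n}
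=\mathsf A_{\mathbf n}+\sum_{\substack{\mathbf n'+\mathbf n''=\mathbf n\\ \mathbf n',\mathbf n''\ne0}}(\sP_{\mathbf n'}\mathsf A_{\mathbf n''}-\Omega_{\mathbf n''}\sP_{\mathbf n'})=:\mathsf R_{\mathbf n}.
\]
With $v=z|\mathbf n|$ we get $\Omega_{\mathbf n}=\frac1{2\pi\ii}\oint_{|v|=1}(v+\operatorname{ad}\omega)^{-1}\mathsf R_{\mathbf n}\,dv$. Hence $\|\sP_{\mathbf n}\|'+\|\Omega_{\mathbf n}\|\le C\|\mathsf R_{\mathbf n}\|'$. Put
\[
\mathsf m=\sum_{\mathbf n\ne0}(\|\sP_{\mathbf n}\|'+\|\Omega_{\mathbf n}\|)\mathbf y^{\mathbf n},\qquad
\mathsf a=\sum_{\mathbf n\ne0}\|\mathsf A_{\mathbf n}\|'\mathbf y^{\mathbf n}.
\]
Then $\mathsf m\le C(\mathsf a+\mathsf m\mathsf a+\mathsf m^2)$ coefficientwise. The corresponding equation has a convergent solution vanishing at $0$, and this solution majorizes $\mathsf m$. Thus $\sP$ is tame, and so is $(\cL^T)^{-1}=\bI\sP^{-1}$.

The coefficients of $(\cL^T)^{-1}$ are polynomials in $1/z$. By the maximum principle on $|z|\ge r_{\mathbf n}$, they satisfy \eqref{eq:tame} for all $z\neq0$. This proves the convergence of $(\cL^T)^{-1}$ and, by adjunction, of $\cL^T$. It also proves that of $\tau$, which is the coefficient of $1/z$ in $(\cL^T)^{-1}1$.

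Let $\mathsf G$ be the part of $\sP^{-1}$ with $|\mathbf n|\le1/|z|$. It is bounded for small $\mathbf y$. All coefficients of $\bI^{\rm tr}\mathsf G$ satisfy \eqref{eq:tame}, and they agree with those of $(\cL^T)^{-1}$ for $|\mathbf n|\le1/|z|$. The difference is therefore $O\big(e^{C/|z|}(C|\mathbf y|)^{1/|z|}\big)$, which is $O(e^{-2/|z|})$ for small $\mathbf y$.
\end{proof}

For $E\in\mathcal D^b_T(\cY)$ put
\[
\cZ_0(E)=q^{-p/z}z^{-\deg/2}z^{\hat c_1}\widehat\Gamma\,(2\pi\ii)^{\deg/2}\ch^TE,
\]
where $\hat c_1=\sum_i\hat D_i-\sum_j\hat L_j$ and $\widehat\Gamma=\prod_i\Gamma(1+\hat D_i)/\prod_j\Gamma(1+\hat L_j)$. The degree operator also acts on $\alpha$.

\begin{lemma}\label{lem:residue}
After the substitution $\alpha=z\beta$, the pairing $(\cZ_0(E),\bI^{\rm tr}(-z)P_i(p))$ is holomorphic on the polydisc $|\beta_j|\le\epsilon_0^{\,j}$. On the torus $|\beta_j|=\epsilon_0^{\,j}$ it equals $\Theta(E)$ for some amplitude, up to a bounded change of cutoff, with
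\begin{equation}\label{eq:Phi}
\rho=1,\qquad\Phi(\sigma)=\langle\log q,\sigma\rangle+t(\sigma)+\pi\ii\sum_{j>m}Q_j(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
The pairing is a finite sum of equivariant integrals over $X$ of convergent power series in degree two classes. So it is holomorphic for small $\beta$. Put $s=p/z-d$. By the functional equation of $\Gamma$, the term indexed by $d$ is $z^{k-m+\sum\beta_j}$ times
\[
\int_X\prod_{j\le m}\hat D_j\cdot P_i(zs)\,e^{-(\langle\log q,zs\rangle+t(zs))/z}z^{\kappa(s)}\,
\frac{\prod_{j\le m}\Gamma(s_j)}{\prod_{j>m}\Gamma(-s_j)}\,\Big(\frac{2\pi\ii}z\Big)^{\deg/2}\ch^TE .
\]
For $j>m$ use
\[
\frac1{\Gamma(-s_j)}=\frac{s_j}{2\pi\ii}\,e^{-\pi\ii s_j}(1-e^{2\pi\ii s_j})\,\Gamma(s_j).
\]
Now localize to the fixed points of $X$, which are indexed by $\fB(\xi)$. At the point $J$, the factors $\hat D_j\Gamma(s_j)$ with $j\in J$ become $z\Res_{s_j}\Gamma$, so only $s\in\Pi_J$ contribute. The Chern character times $\prod_{j>m}(1-e^{2\pi\ii s_j})$ is the character of the pushforward of $E$ to $X\times\bA$. By Kn\"orrer periodicity this is $E(s)$. The factors $e^{-\pi\ii s_j}$ give the last term of \eqref{eq:Phi}, and the remaining factors form an amplitude.
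\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:birkhoff}, the map $\mathbf y\mapsto(q,\tau(\mathbf y)|_{\alpha=0})$ is a local biholomorphism at $0$. By the same lemma and Proposition \ref{prop:corr}(2), the operator $\cL$ on $H^*(Y)$ converges for small $q$ and small ambient $\tau$. Hence so does the connection.

Its domain of absolute convergence $B\subset H_{\rm amb}$ retracts onto the convex tube $B\cap H^2(Y)$, so it is simply connected. It is stable under the Euler flow, and under subtracting ambient classes that are nef on $Y$. If $c_1(Y)$ is ample, these two operations show that $B\supset\iota^*H^2(X)$.

Choose $\epsilon$ less than $\pi/4$ divided by the number of vertices of the tree. Consider the $\mathbf y$ with $|\log q+R\xi|<1$ and $t$ small. The function \eqref{eq:Phi} satisfies \eqref{eq:hyp} with $C_0$ independent of $R$. For large $R$, both Proposition \ref{prop:MB} and Lemma \ref{lem:birkhoff} apply, and $|u_\ell|<1$. The corresponding parameters $\bft$ fill an open subset of $B$, so we may fix one in $B^\circ$. By the choice of $\epsilon$, there is a separating $\theta$ such that $\theta$ and $\theta+\pi$ both have distance at least $\epsilon$ from $\Xi$.

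Work along either of these two rays, with the terminal decomposition given by Proposition \ref{prop:MB}. For $E\in\cA_\ell^T$ we have
\[
(\cL^T\cZ_0(E),P_i(p))=(\cZ_0(E),\cL^T(-z)^{-1}P_i(p)).
\]
Apply Lemmas \ref{lem:birkhoff} and \ref{lem:residue}, Proposition \ref{prop:MB}, and Cauchy's inequalities in $\beta$. They show that each Taylor coefficient in $\alpha$ of order less than $M$ of this expression is $\preccurlyeq e^{-u_\ell/z}$. The map $\gamma\mapsto((\gamma,P_i(p)))_i$ is injective, because $\prod_j\hat L_j$ is not a zero divisor. It raises complex degree by at most $k$. So the components of $\cL^T\cZ_0(E)$ of complex degree at most $2\dim X$ are $\preccurlyeq e^{-u_\ell/z}$.

By Proposition \ref{prop:corr}, the operator
\[
\cL^Tq^{-p/z}z^{-\deg/2}z^{\hat c_1}\widehat\Gamma\,(2\pi\ii)^{\deg/2}\,\pi_\ell^T\,(z/2\pi\ii)^{\deg/2}
\]
lies in the completion of $\mathcal C$. In any bounded range of degrees, $\pi_\ell^TP_i(p)$ is a linear combination of classes $\ch^TE$ with $E\in\cA_\ell^T$. Hence the components of this operator of complex degree at most $\dim Y$ are $\preccurlyeq e^{-u_\ell/z}$. Applying $\operatorname{sp}$ gives
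\[
\cZ^K(V)(\bft,z)\preccurlyeq e^{-u_\ell/z}\qquad\text{for all }V\in K(\cA_\ell).
\]
The numbers $u_\ell$ are the same for the two rays, and the corresponding components are dg equivalent. Theorem \ref{thm:criterion} completes the proof. \qed

\subsection{Corollary for del Pezzo surfaces}
\begin{proof}[Proof of Corollary \ref{cor:dP}]
We show that every nonzero $\cA_\ell$ is generated by an exceptional object. If $k=0$, the weights of every model in the tree lie in an open half-space. A terminal vertex then has $\bL=0$ or $U_\xi=\varnothing$, which proves the claim. This covers $\bP^2$ and $\bP^1\times\bP^1$.

Let $Y_r$ be the blow-up of $\bP^2$ at distinct points $\{l_j=l'_j=0\}$, $1\le j\le r$, where $l_j,l'_j$ are linear forms. It is cut out in $\bP^2\times(\bP^1)^r$ by the equations $f_j=l_jy_j+l'_jy'_j$, where $(y_j:y'_j)$ are coordinates on the $j$-th line. Its cohomology is ambient. Let $h_0,\dots,h_r$ be the hyperplane classes, so that $\kappa=(3-r)h_0+\sum_{j\ge1}h_j$. Take $\xi=\sum_j\xi_jh_j$ with $0<\xi_r<\dots<\xi_1\ll\xi_0$.

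The first wall is $\xi_r=0$, and $\nu=b=1$ there. The child $(\sM',\xi')$ is the model of $Y_{r-1}$, with $\xi'$ of the same form. In the other child, the coordinate multiplying $f_r$ is nonzero and can be set to $1$. The quotient is then a vector bundle over $\bP^2\times(\bP^1)^{r-1}$. The potential is linear on its fibres and is given by the section $(l_r,l'_r,f_1,\dots,f_{r-1})$, which cuts out a reduced point. By Kn\"orrer periodicity this child has category $\Db(\mathrm{pt})$, which admits no nontrivial decomposition. The claim follows by induction on $r$.

Theorem \ref{thm:criterion} now gives Gamma-II on $B$, with components generated by exceptional collections. The quantum cohomology is generically semisimple \cite{BM04}, so the eigenvalues are simple at a general point. There each component is generated by one exceptional object $E_i$. The section $\cZ^K(E_i)$ is proportional to the normalized asymptotically exponential flat section for $u_i$. Both have self-pairing $1$, so they agree after a shift of $E_i$. This is Gamma conjecture II, whose validity is independent of the semisimple point \cite[Remark 4.6.3]{GGI16}.
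\end{proof}

\section{Mellin--Barnes estimates along the minimal model program}

We prove Proposition \ref{prop:MB} by induction on the tree. Replacing $z$ by $z/\rho$ and $\Phi$ by $(\Phi(\rho\sigma)-\Phi(0))/\rho-\kappa(\sigma)\log\rho$, we may assume that $\rho=1$ and $\Phi(0)=0$. The constants $C,\eta,K_0,K,c_1,c$ below depend only on $\sM,\xi,C_0,\epsilon$. They are chosen before $R$. The bounds implicit in $\preccurlyeq$ may depend on $R$, $\Phi$ and $\theta$.

\subsection{The size of a term}
By \eqref{eq:hyp} and the Borel--Carath\'eodory inequality,
\begin{equation}\label{eq:BC}
|d\Phi_\sigma-d\Phi_0|\le C|\sigma|\qquad(|\sigma|\le3/2).
\end{equation}
Let $g(x)=\Re(x\log x-x)$, with the principal logarithm. This function is continuous on $\bC$ and satisfies
\[
g(rx)=rg(x)+r\log r\,\Re x\quad(r>0),\qquad g(-x)=-g(x)-\pi|\Im x|.
\]
Stirling's formula and the reflection formula give
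\begin{equation}\label{eq:stirling}
\log|\Gamma(x)|=g(x)+O(\log(2+|x|))
\end{equation}
when $x$ stays at a fixed distance from the poles. At the poles the same formula holds for $\log|\Res_x\Gamma|$. A bounded shift of $x$ affects only the error term.

Since $\Im s$ is bounded on $\Pi_J$, the term of \eqref{eq:Theta} at a point $s\in\Pi_J$ with $|zs|\le3/2$ is
\begin{equation}\label{eq:term}
\preccurlyeq\exp\big(\langle R\xi+\kappa\log|zs|,\Re s\rangle+C|s|\big).
\end{equation}
For $j\in J$ we have $Q_j(\Re s)\le O(1)$. We conclude:
\begin{enumerate}
\item[($*$)] If all coordinates of $R\xi+\kappa\log|zs|$ in the basis $Q_J$ exceed a suitable constant, then the term is $\preccurlyeq e^{-|s|}$.
\end{enumerate}
For large $R$ this applies near $|zs|=1$. Since we will have $|u_\ell|\le1/2$, it proves the assertion about the cutoff.

If $(\sM,\xi)$ is terminal, the whole ray $\xi-\bR_{\ge0}\kappa$ lies in the cone of $Q_J$ for each $J\in\fB(\xi)$. The coordinates in ($*$) are then nondecreasing along the ray, so ($*$) applies to every term. The number of terms is polynomial in $1/|z|$. Thus $\Theta(E)\preccurlyeq1$, and we take $u_\ell=0$ and $\Xi=\varnothing$.

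\subsection{Reduction to one variable}
Now let $\xi'=\xi-h\kappa$ be the first point on a wall, and use the notation of Section \ref{sec:windows}. We have
\[
\fB(\xi_\pm)=\fB^0\sqcup\{J_0\cup\{i\}:J_0\in\fB',\ i\in I_\pm\},\qquad\fB(\xi)=\fB(\xi_+).
\]
Here $\fB^0$ consists of the bases whose cone contains $\xi'$ in its interior, and $\fB'$ is the set $\fB(\xi')$ of the model $\sM'$. Put
\[
\varrho=e^{-Rh},\qquad\Lambda=\varrho/|z|,\qquad\Lambda_-=e^{-R\delta}\Lambda .
\]
Then $R\xi+\kappa\log|zs|=R\xi'+\kappa\log(|s|/\Lambda)$. For $J=J_0\cup\{i\}$, the $Q_i$-coordinate of this vector is $(\nu/a_i)\log(|s|/\Lambda)$. In the ranges below, its other coordinates are at least $\eta R$ for some $\eta>0$, and so are all its coordinates when $J\in\fB^0$. By ($*$), if $K_0$ is large, a term is $\preccurlyeq e^{-|s|}$ in each of the cases
\begin{equation}\label{eq:ranges}
\begin{aligned}
&J\in\fB(\xi_+)\text{ and }|s|\ge K_0\Lambda;\\
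&J\in\fB(\xi_-)\text{ and }\Lambda_-\le|s|\le\Lambda/K_0;\\
&J\in\fB^0\text{ and }|s|\ge\Lambda_- .
\end{aligned}
\end{equation}

The points of $\Pi_{J_0\cup\{i\}}$ lie on the lines $s=s'+v\lambda$, where $s'\in\bL'_\bC$ runs over the set $\Pi_{J_0}$ of $\sM'$. Let $c>0$ be a small constant. Call a line \emph{near} if $|s'|\le c\Lambda$, and \emph{far} otherwise. On a far line, the exponent in \eqref{eq:term} for $|s|\le K_0\Lambda$ is at most
\[
R\langle\xi',\Re s'\rangle+C'\Lambda\le-(\eta Rc-C')\Lambda+O(1),
\]
where $C'$ depends on $K_0$ but not on $R$. Together with \eqref{eq:ranges}, this shows that for large $R$ all terms of $\Theta(E)$ on far lines are $\preccurlyeq e^{-K_0\Lambda}$.

Suppose that $E$ is defined on $U_{\xi'}\times\bA$. For every $s$ on a line, the element $(e^{2\pi\ii s},e^{2\pi\ii\beta})$ fixes $(x_{J_0},0)$. Its supertrace on the fibre there is a Laurent polynomial in $e^{2\pi\ii v}$. The coefficients are bounded, and the exponents are $\lambda$-weights of $E|_Z$. For $s\in\Pi_{J_0\cup\{i\}}$ this supertrace equals $E(s)$, because the element fixes the affine line through $x_{J_0}$ and $x_{J_0\cup\{i\}}$. So we denote it by $E(s)$ on the whole line.

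Let $\mathsf F(v)$ be the summand of \eqref{eq:Theta} at $s=s'+v\lambda$, with $J$ replaced by $J_0$ and the determinant taken in $\bL'$. Its poles are simple. The terms on this line belonging to $J_0\cup\{i\}$ are the residues of $\mathsf F$ if $i\in I_+$, and their negatives if $i\in I_-$.

Put $\zeta=v/\Lambda$. On a near line, the $I_+$-poles have $\Re\zeta\le Cc+o(1)$ and the $I_-$-poles have $\Re\zeta\ge-Cc-o(1)$. All poles have $\Im\zeta=O(1/\Lambda)$, and they lie in finitely many arithmetic progressions in $v$. We move the contours below by $O(1/\Lambda)$ where they cross the real axis, so that $v$ stays at a fixed distance from the poles.

Define $\zeta_n$ and its logarithm by
\[
\nu\log\zeta_n=d\Phi_0(\lambda)-\nu(\log\varrho+\ii\theta)-\sum_{i\notin I_0}a_i\log|a_i|-\pi\ii(2n+b),
\]
and write $\log\zeta_n=\log r_0+\ii\psi_n$. Since $\xi'(\lambda)=0$, \eqref{eq:hyp} gives $|\log r_0|\le C$. The angles $\psi_n$ decrease in steps of $2\pi/\nu$. Put
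\[
\mathsf h(\zeta)=\nu\Re\big(\zeta\log(\zeta/r_0)-\zeta\big),\qquad
\mathsf h_n(\zeta)=\mathsf h(\zeta)+\nu\psi_n\Im\zeta .
\]
We enlarge $K_0$ so that $K_0\ge\nu r_0+1$, and then choose $K$ much larger than $K_0$.

\begin{lemma}\label{lem:line}
Let $\varepsilon>0$. Suppose that $c$ is small and $R$ is large, and replace $E(s)$ by $e^{2\pi\ii nv}$. On a near line, for $|\zeta|\le2K$ and away from the poles,
\[
\mathsf F\preccurlyeq e^{\Lambda(\mathsf h_n(\zeta)+\varepsilon)}\ \text{ if }\Im\zeta\ge0,\qquad
\mathsf F\preccurlyeq e^{\Lambda(\mathsf h_{n-b}(\zeta)+\varepsilon)}\ \text{ if }\Im\zeta\le0 .
\]
\end{lemma}

\begin{proof}
Put $\mathsf t=d\Phi_0-\kappa(\log\varrho+\ii\theta)$. By \eqref{eq:BC} and \eqref{eq:stirling},
\[
\mathsf F\preccurlyeq\exp\Big(-\Re\mathsf t(s)-2\pi n\Im v+\Lambda\sum_{i\in I}g(Q_i(s)/\Lambda)+CK^2\varrho\Lambda\Big).
\]
We have $|\Re\mathsf t+R\xi'|\le C_0$. So $-\Re\mathsf t(s')$ is bounded above on $\Pi_{J_0}$ when $R$ is large. As $c\to0$, the sum over $i$ tends uniformly to
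\[
\sum_ig(a_i\zeta)=\nu g(\zeta)+\Re\zeta\sum_{i\notin I_0}a_i\log|a_i|-\pi b|\Im\zeta| .
\]
Since $\varrho\to0$ as $R\to\infty$, the lemma follows from the definition of $\zeta_n$.
\end{proof}

In \eqref{eq:sod} we take for $n_0$ the least integer with $\psi_n\le\pi$, and for $n_1$ the least integer with $\psi_n\le0$. Then $n_0\le n_1\le n_0+\nu$. We treat the two kinds of component in turn.

\subsection{The window component}
The restriction of $\Phi$ satisfies \eqref{eq:hyp} for $(\sM,\xi_-)$ with radius $\rho_-=e^{-R\delta}\varrho$. For the terminal vertices below this child we take the numbers $u_\ell$ and the decomposition given by induction. Thus $|u_\ell/z|\le\Lambda_-/2$. Let $\Theta_-$ be the corresponding sum, with the same amplitude. It suffices to prove
\begin{equation}\label{eq:window}
\Theta(E)-\Theta_-(E)\preccurlyeq e^{-\Lambda_-}\qquad\text{for }E\in\cW_{[n_1,n_1+b-1]} .
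\end{equation}

For $n_1\le n<n_1+b$ we have $\psi_n\le0<\psi_{n-b}$. Lemma \ref{lem:line} therefore gives $\mathsf F\preccurlyeq e^{\Lambda(\mathsf h+\varepsilon)}$ in both half-planes. Consider the closed contour formed by the left half of the circle $|\zeta|=K$, the right half of the circle $|\zeta|=1/K$, and two segments of the imaginary axis. We may assume $\log K\ge|\log r_0|+2$. On this contour,
\[
\mathsf h(\zeta)\le-|\Re\zeta|-\arg\zeta\cdot\Im\zeta\le-|\zeta|\le-1/K .
\]
With $\varepsilon\le1/(2K)$, the sum of the enclosed residues on each near line is $\preccurlyeq e^{-\Lambda/(2K)}$.

For small $c$, the $I_+$-poles outside the contour have $|s|\ge K_0\Lambda$. The $I_-$-poles inside it have $|s|\le\Lambda/K_0$, and they include all those that occur in $\Theta_-$. The terms with $J\in\fB^0$ and $|s|\le\Lambda_-$ cancel in \eqref{eq:window}. So the left side of \eqref{eq:window} differs from the sum of the enclosed residues only by terms on far lines and terms in the ranges \eqref{eq:ranges}. For large $R$ this proves \eqref{eq:window}.

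\subsection{The saddle point components}
We first define the new phase functions, without reference to $\theta$. Let $\sigma'\in\bL'_\bC$ satisfy $|\sigma'|<2c\varrho$. On the line $\sigma=\sigma'+\varrho\zeta'\lambda$, consider the equation
\begin{equation}\label{eq:saddle}
\prod_{i\notin I_0}Q_i(\sigma)^{a_i}=\exp d\Phi_\sigma(\lambda).
\end{equation}
By \eqref{eq:BC}, for small $c$ and large $R$ it is a small perturbation of $(\zeta')^\nu=\text{const}$ near $|\zeta'|=r_0$. So it has $\nu$ simple solutions there, holomorphic in $\sigma'$. Near each solution put
\begin{equation}\label{eq:Psi}
\Psi(\sigma)=\Phi(\sigma)-2\pi\ii n\varpi(\sigma)-\sum_{i\notin I_0}Q_i(\sigma)\big(\log Q_i(\sigma)-1\big),
\end{equation}
with $n$ and the logarithms chosen so that $d\Psi(\lambda)=0$ at the solution. Let $\Phi'(\sigma')$ be the value of $\Psi$ there. A different choice, or a change of $\Phi$ by an element of $2\pi\ii\bL^\vee$, changes $\Phi'$ by an element of $2\pi\ii(\bL')^\vee$.

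At the solution $d\Phi'=d\Psi$, and $\log|Q_i(\sigma)|=\log\varrho+O(1)$ for $i\notin I_0$. With $\kappa'=\sum_{i\in I_0}Q_i$ this gives
\[
\Re d\Phi'=-R\xi-(\kappa-\kappa')\log\varrho+O(1)=-R\xi'+\kappa'\log\varrho+O(1).
\]
So $\Phi'$ satisfies \eqref{eq:hyp} for $(\sM',\xi')$, with radius $c\varrho$ and a constant independent of $R$. We attach the $\nu$ functions $\Phi'$ to the $\nu$ copies of this child and obtain their numbers $u_\ell$ by induction. They satisfy $|u_\ell-\Phi'(0)|\le c\varrho/2$ and $|u_\ell|\le C\varrho\le1/2$. Let $\Xi$ be the union of the sets given by all children and of the $\nu$ directions $\theta$ for which some $\psi_n$ equals $\pi$. This proves part (1) of the proposition.

Now let $\theta$ be as in part (2), and let $n_0\le n<n_0+\nu$. Then $|\psi_n|\le\pi-\epsilon$. We match $\Upsilon_n$ with the solution of \eqref{eq:saddle} near $\zeta'=e^{\ii\theta}\zeta_n$.

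Let $E=\Upsilon_n(E')$. The terms with $J\in\fB^0$ vanish, since these $J$ meet $I_-$ and so $x_J\notin S$. On each line, the Koszul resolution gives
\[
E(s)=E'(s')\,e^{2\pi\ii nv}\prod_{i\in I_-}(1-e^{-2\pi\ii s_i}).
\]
The product cancels the $I_-$-poles. It is bounded for $\Im v\ge0$ and is $O(e^{2\pi b|\Im v|})$ for $\Im v\le0$. By Lemma \ref{lem:line}, on near lines and away from the $I_+$-poles,
\begin{equation}\label{eq:koszul}
\mathsf F\preccurlyeq e^{\Lambda(\mathsf h_n(\zeta)+\varepsilon)} .
\end{equation}
At the cancelled poles this follows from the maximum principle.

\begin{lemma}
On the parabola $\zeta=(\sqrt{\zeta_n}+\ii x)^2$, $x\in\bR$, the function $\mathsf h_n$ attains its maximum only at $x=0$, and this maximum is nondegenerate.
\end{lemma}

\begin{proof}
By symmetry assume $\psi_n\ge0$. Put $\omega(x)=\sqrt{\zeta_n}+\ii x$, which has positive real part. Then
\[
\frac{d\mathsf h_n}{dx}=-4\nu\Im\Big(\omega(x)\log\frac{\omega(x)}{\omega(0)}\Big)=-4\nu\int_0^x\Re\frac{\omega(x)}{\omega(x')}\,dx' .
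\]
The integrand is positive when $\Im\omega(x)\ge0$, since $\omega(x)$ and $\omega(x')$ then lie in the first quadrant. This proves the claim on the upper half of the parabola, and the second derivative at $0$ is $-4\nu$. For the lower half use $\mathsf h_n(\bar\zeta)=\mathsf h_n(\zeta)-2\nu\psi_n\Im\zeta$.
\end{proof}

Close the part of the parabola inside $|\zeta|=K$ by the arc of this circle through $-K$. For large $K$ we have $\mathsf h_n\le-K$ on that arc, while $\mathsf h_n(\zeta_n)\ge-\nu r_0$. For small $c$, the $I_+$-poles outside this contour have $|s|\ge K_0\Lambda$.

Fix a short arc $\mathfrak a$ of the parabola around $\zeta_n$. The possible values of $\zeta_n$ lie in a compact subset of the cut plane. So there is $c_1\in(0,1/4)$ such that $\mathsf h_n\le\mathsf h_n(\zeta_n)-4c_1$ on the rest of the contour. Take $\varepsilon,c\le c_1$. The residue theorem, \eqref{eq:koszul}, \eqref{eq:ranges} and the bound on far lines give
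\begin{equation}\label{eq:arc}
\Theta(E)-\sum_{\text{near lines}}\frac1{2\pi\ii}\int_{\Lambda\mathfrak a}\mathsf F\,dv\ \preccurlyeq\ e^{\Lambda(\mathsf h_n(\zeta_n)-3c_1)} .
\end{equation}

It remains to recognize the sum in \eqref{eq:arc}. Remove from $\mathsf F$ the factors $E'(s')$, $z^{\kappa'(s')}$ and $|\det Q_{J_0}|^{-1}$, and the factors indexed by $I_0$. None of these depends on $v$. The remaining integrand is independent of $J_0$, and it is holomorphic in $\sigma'=zs'$ on the ball $|\sigma'|<2c\varrho$. For $i\in I_-$ write
\[
\Gamma(s_i)(1-e^{-2\pi\ii s_i})=2\pi\ii\,e^{-\pi\ii s_i}/\Gamma(1-s_i).
\]
Near $\mathfrak a$, all arguments of $\Gamma$ are now large and stay in a closed sector avoiding the negative axis. By Stirling's formula the integrand is $\preccurlyeq e^{-\Psi(zs)/z}$. Here $\Psi$ is \eqref{eq:Psi}, where $\log Q_i(zs)$ means $\log z+\log Q_i(s)$ for $i\in I_+$ and $\log z+\log(-Q_i(s))-\pi\ii$ for $i\in I_-$.

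Up to a term independent of $\zeta$, which vanishes at $\sigma'=0$, the function $-\Psi/(z\Lambda)$ is uniformly close to $\nu\zeta(\log\zeta-\log\zeta_n-1)$. The latter has real part $\mathsf h_n$, and the endpoints of $\mathfrak a$ lie in the two opposite valleys of its saddle point $\zeta_n$. Apply the holomorphic Morse lemma with parameters. For small $c$ and large $R$, it lets us deform $\mathfrak a$, with fixed endpoints, to a path of bounded length on which $\Re(\Psi/z)\ge\Re(\Phi'(\sigma')/z)$. The integral is therefore $a'(\sigma')e^{-\Phi'(\sigma')/z}$ for some amplitude $a'$.

Thus the sum in \eqref{eq:arc} is exactly the sum \eqref{eq:Theta} for $E'$ and $(\sM',\xi')$, with radius $c\varrho$, phase function $\Phi'$ and amplitude $a'$. If $E'$ lies in the $\ell$-th component, this sum is $\preccurlyeq e^{-u_\ell/z}$ by induction. For large $R$ we also have
\[
-\Re(u_\ell/z)\ge-\Re(\Phi'(0)/z)-c\Lambda\ge\Lambda(\mathsf h_n(\zeta_n)-2c_1).
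\]
So the error in \eqref{eq:arc} is $\preccurlyeq e^{-u_\ell/z}$ as well. This proves Proposition \ref{prop:MB}. \qed

\section{Correspondences on the universal complete intersection}\label{sec:corr}

We prove Proposition \ref{prop:corr}. If $k=0$, we take for $\mathcal C$ the whole endomorphism algebra and for $\operatorname{sp}$ the non-equivariant limit. So assume $k\ge1$.

Write $A_*^T$ for equivariant Chow groups with complex coefficients. Let $\cY^{(2)}=\cY\times_\bA\cY$, with points $(x,x',f)$. The variety $\cY$ is nonsingular, and it is proper over $\bA$. So $A^T_*(\cY^{(2)})$ is an algebra under composition of correspondences. It acts on $H_T^*(\cY)=H_T^*(X)$, from the second factor to the first. It also acts on $H^*(Y)$, by restriction to the fibre $Y\times Y$.

\subsection{Tautological correspondences}
For $J\subset\{1,\dots,k\}$, let $X\to X_J$ be the toric morphism with connected fibres defined by $\sum_{j\in J}L_j$. Put $\Delta_J=X\times_{X_J}X$. For $j\in J$, the bundle $L_j$ and its sections descend to $X_J$, so $f_j(x)=f_j(x')$ on $\Delta_J\times\bA$. Hence the sections
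\begin{equation}\label{eq:sections}
f_j(x')\quad(1\le j\le k),\qquad f_j(x)\quad(j\notin J)
\end{equation}
cut out a subscheme of $\cY^{(2)}$. For $c\in A_*^T(\Delta_J)$, apply their localized first Chern classes \cite[Section 14.1]{Ful98} to $c\times[\bA]$. Denote the result by $\gamma_J(c)\in A^T_*(\cY^{(2)})$. We call sums of such classes \emph{tautological}.

\begin{lemma}\label{lem:faithful}
Tautological classes form a subalgebra, which acts faithfully on $H_T^*(X)$.
\end{lemma}

\begin{proof}
In a composite of two such classes, the equation $f_j=0$ is imposed at three points of $X$. For $j\in J\cup J'$, the equation at the middle point coincides with one at an end point. For the other $j$ it becomes $\hat L_j$ after pushforward. Thus
\[
\gamma_J(c)\circ\gamma_{J'}(c')=\gamma_{J\cap J'}\Big(c\circ\prod_{j\notin J\cup J'}\hat L_j\circ c'\Big),
\]
where the composition on the right is taken over $X$. This proves the first assertion.

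Let $T_X=(\bC^\times)^m$, and let $\lambda_j$ be the pullback of $\hat L_j$ from the second factor. Then $A^T_*(\Delta_J)=A_*^{T_X}(\Delta_J)[\lambda_1,\dots,\lambda_k]$. For $j\in J$, excess intersection gives $\gamma_J(\lambda_jc)=\gamma_{J\setminus\{j\}}(c)$. So every tautological class can be written as $\sum_J\gamma_J(c_J)$, where $c_J$ involves only the $\lambda_j$ with $j\notin J$. It acts on $H_T^*(X)$ through the class
\[
\sum_Jc_J\prod_{j\notin J}\lambda_j\in H^*_{T_X}(X\times X)[\lambda_1,\dots,\lambda_k].
\]
Different $J$ contribute different monomials. It is therefore enough to show that a nonzero class $c\in A_*^{T_X}(\Delta_J)$ acts nontrivially on $H^*_{T_X}(X)$.

Order the orbits of $X_J$ so that the initial unions are open. Consider the first union over which $c$ is nonzero, and let $O$ be its last orbit. Over this union, $c$ is the pushforward of a nonzero class $c'$ on the part of $\Delta_J$ above $O$. The preimage in $X$ of the affine toric neighbourhood of $O$ is a product $U\times O$. Here $U$ is a smooth toric variety, projective over an affine toric variety with a fixed point. Let $F\subset U$ be the fibre over that point, and let $T_0$ be the stabilizer of $O$.

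The Bia\l ynicki-Birula decomposition paves $F$ by affine spaces. So $c'$ is a nonzero element of the free $A^*_{T_0}(\mathrm{pt})$-module $A_*^{T_0}(F\times F)$. After localization it is a nonzero matrix in the basis of fixed points of $U$, and so it acts nontrivially on $A^*_{T_0}(U)$. Restriction from $A^*_{T_X}(X)$ to $A^*_{T_0}(U)$ is surjective and commutes with the action. Hence $c$ acts nontrivially.
\end{proof}

Let $\mathcal C$ be the algebra of tautological classes, and let $\operatorname{sp}$ be its action on $H^*(Y)$. Taking $J=\{1,\dots,k\}$ and $c$ supported on the diagonal of $X$ proves Proposition \ref{prop:corr}(1).

\subsection{Gromov--Witten correspondences}
\begin{proof}[Proof of Proposition \ref{prop:corr}(2)]
Let $\overline M=\overline M_{0,l+2}(X,d)$, and let $x,x'$ denote the first two evaluation maps. Let $\mathcal V_j$ be the vector bundle of sections of $L_j$ along the curves. The universal section $f_j$ gives a section of $\mathcal V_j$ on $\overline M\times\bA$. Let $\mathsf e_j$ be its localized Euler class. For $c\in A_*^T(\overline M)$, push $\mathsf e_1\cdots\mathsf e_k(c\times[\bA])$ forward to $\cY^{(2)}$.

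When $c$ is the virtual class capped with the insertions in \eqref{eq:L}, this correspondence acts on $H_T^*(X)$ as a coefficient of $\cL^T$. By functoriality of virtual classes \cite{KKP03}, it restricts on $Y\times Y$ to the same coefficient of $\cL$. We show that it is tautological for every $c$.

The evaluation $\mathcal V_j\to x^*L_j$ is surjective. Its kernel surjects onto $x'^*L_j$ outside a closed substack $\overline M_j$. On $\overline M_j$, the bundle $L_j$ has degree zero on the chain of components joining the two markings. So $\bigcap_{j\in J}\overline M_j$ maps to $\Delta_J$. Let $\mathsf e_j'$ and $\mathsf e_j''$ be the localized Euler classes of $f_j(x)$ and of $(f_j(x),f_j(x'))$. We claim that, for a class $c$ on a closed substack $W$,
\begin{equation}\label{eq:euler}
\mathsf e_jc=\mathsf e_j'c'+\mathsf e_j''c''\qquad\text{on }\{f_j(x)=f_j(x')=0\}\subset W\times\bA,
\end{equation}
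for some $c'$ on $W\cap\overline M_j$ and some $c''$ on $W$. Localized Euler classes commute with each other and with proper pushforward. So applying \eqref{eq:euler} for $j=1,\dots,k$ proves the assertion.

To prove the claim, pass to a finite-dimensional approximation of the Borel construction and assume that $c=[W]$ with $W$ integral. If $W\subset\overline M_j$, take $c''=0$ and let $c'$ be the Euler class of the kernel of $\mathcal V_j\to x^*L_j$. Otherwise blow up $W$ so that this kernel has image $x'^*L_j(-D)$, where $D$ is an effective Cartier divisor lying over $\overline M_j$. Let $\mathcal N$ be the kernel of the resulting surjection. Then $\mathsf e_j[W]$ is obtained from $e(\mathcal N)\cap[W]$ by applying $\mathsf e_j'$ and then the localized Chern class of $x'^*L_j(-D)$. The latter is the localized class of $f_j(x')$ minus intersection with $D$. So \eqref{eq:euler} holds with $c''$ and $c'$ the pushforwards of $e(\mathcal N)\cap[W]$ and $-e(\mathcal N)\cap[D]$.
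\end{proof}

\subsection{The projectors}
We use two standard facts about factorizations; see \cite{Hir17}. First, for a flat potential on a smooth variety, every factorization is isomorphic to a coherent sheaf on the zero fibre, and restrictions of vector bundles to that fibre give zero. Second, a potential $\sum_i\mathsf u_i\mathsf v_i$ has a Koszul factorization, which is symmetric in $\mathsf u$ and $\mathsf v$ up to shift and twist. If $\mathsf u$ is a regular sequence on a sheaf $\mathcal F$, the tensor product of $\mathcal F$ with this factorization is isomorphic to $\mathcal F/(\mathsf u)$.

\begin{proof}[Proof of Proposition \ref{prop:corr}(3)]
Take $\cY$ as parameter space. The structure sheaf $\mathcal K$ of $\cX\times_X\cY\subset\cX\times\cY$ is the kernel of the Kn\"orrer functor. Let $\mathcal K_\ell$ be its components in the terminal decomposition. By (F), the kernel $\mathcal K_\ell$ sends each object of $\mathcal D^b_T(\cY)$ to its $\ell$-th component. Its restriction to $\cX\times Y$ does the same for $\Db(Y)$.

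The restriction of $\mathcal K_\ell$ to the zero section $X\times\cY$ is a complex supported on $\cY^{(2)}$, because the fibre derivatives of $w$ act on it by zero. Let $\mathsf k_\ell\in G_0^T(\cY^{(2)})$ be its class. Then $\mathsf k_\ell$ induces the $\ell$-th projection on the equivariant $K$-group of $\cY$, and it restricts to the class of the projection kernel on $Y\times Y$. By equivariant Riemann--Roch \cite{EG00}, it suffices to prove the following claim: $\mathsf k_\ell$ is a linear combination of Koszul complexes of the sections \eqref{eq:sections}, with coefficients in coherent sheaves on the $\Delta_J$. Indeed, the Riemann--Roch classes of such complexes are tautological in each degree, and remain so after multiplication by Todd classes.

We change the parameter space twice. First pull back along $\cX\times_X\cY\to\cY$ and push forward to $\cX\times\bA$. This gives factorizations on $\cX\times\cX\times\bA$ of the difference of the two potentials. The operation preserves components by (F), and it preserves the class of the restriction to the zero section. By the symmetry of Koszul factorizations, it takes $\mathcal K$ to the structure sheaf of the diagonal of $\cX$ times $\bA$, up to a shift and a line bundle from the parameter space. So we may work with the components of this diagonal.

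Next regard $\bA$ as a space of functions on $\cX$. Enlarge it to a finite-dimensional $T$-stable space $\bA'$ that generates the ring $\cO(\cX)$. Let the extra $\bC^\times$ act with weight $1-n$ on the part of $\bA'$ of fibre degree $n$. The potential
\[
W(\mathbf x,\mathbf x',f)=f(\mathbf x)-f(\mathbf x')\qquad\text{on }\cX\times\cX\times\bA'
\]
is then semi-invariant. By (F), the components of the diagonal over $\bA$ are restrictions of its components over $\bA'$. So it is enough to prove the claim for the class attached to an arbitrary factorization of $W$.

Let $\Sigma\subset\cX\times\cX$ be the fibre product over $\operatorname{Spec}\cO(\cX)$. The complement of $\Sigma\times\bA'$ in $W^{-1}(0)$ is a vector bundle over the complement of $\Sigma$. By the localization sequence, the equivariant group $G_0(W^{-1}(0))$ is generated by sheaves pulled back from $\Sigma$ and by restrictions of vector bundles. The latter give zero factorizations.

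Stratify $\Sigma$ by the set $J$ of nonzero fibre coordinates, which is the same for $\mathbf x$ and $\mathbf x'$. The stratum is open in the total space $\Sigma_J$ of $\bigoplus_{j\in J}L_j^{-1}$ over $\Delta_J$. By localization and homotopy invariance, we need only consider the pullback to $\Sigma_J\times\bA'$ of a coherent sheaf $\mathcal F$ on $\Delta_J$.

Restrict this sheaf to $\bA$, and let $y_j,y_j'$ be the fibre coordinates on the two copies of $\cX$. Over $\Delta_J$ the potential is
\[
\sum_{j\in J}(y_j-y_j')f_j(x')+\sum_{j\notin J}\big(y_jf_j(x)-y_j'f_j(x')\big).
\]
The linear forms in $y,y'$ that appear here cut out $\Sigma_J$, and they are a regular sequence on the pullback of $\mathcal F$. So our sheaf is isomorphic to $\mathcal F$ tensored with the Koszul factorization of this expression. Its restriction to $y=y'=0$ is, up to shift and twist, the Koszul complex of the sections \eqref{eq:sections} with coefficients in $\mathcal F$. This proves the claim and the proposition.
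\end{proof}

\end{document}
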